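\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\bS}{{\boldsymbol S}}
\newcommand{\OL}{{\rm OL}}
\newcommand{\id}{{\rm id}}
\newcommand{\ri}{{\rm i}}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\const}{\operatorname{const}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\df}{\stackrel{\mathrm{def}}{=}}
\newcommand{\rf}[1]{(\ref{#1})}
\newcommand{\Pf}{{\bf Proof. }}
\newcommand{\bl}{\blacksquare}

\newtheorem{thm}{\hspace{\parindent}Theorem}[section]
\newtheorem{lem}[thm]{\hspace{\parindent}Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Operator Lipschitz structures on topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

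\begin{abstract}
We prove that every topological manifold of dimension at least $5$ has an atlas with
operator Lipschitz transition maps, and that this structure is unique. The transition maps can
in addition be made differentiable at every point. This sharpens Sullivan's theorem on the existence of
Lipschitz structures. It follows that bounded and trace class perturbations of commuting
self-adjoint tuples with spectrum on such a manifold depend, up to a change of variables,
only on its topological type. In dimension $4$ both existence and uniqueness fail.
\end{abstract}

\maketitle

\tableofcontents

\section{\bf Introduction}
\label{In}

M.G. Krein's trace formula \cite{Kr}
$$
\trace\big(f(A)-f(B)\big)=\int_\R f'(t)\,\boldsymbol{\xi}(t)\,dt
$$
for self-adjoint operators with $A-B$ in the trace class $\bS_1$ raised the question of how much
smoothness perturbation theory requires of $f$. The Lipschitz condition is not enough
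(Farforovskaya \cite{F}), while membership in the Besov class $B^1_{\infty,1}$ is (Peller, see
\cite{Pe1} and the survey \cite{AP2}). The exact class was found by Peller \cite{Pe2} for
self-adjoint operators and by Aleksandrov and Peller \cite{AP1} for unitary ones. It consists of
the {\it operator Lipschitz functions}, those for which $\|f(A)-f(B)\|\le\const\|A-B\|$.

Operator Lipschitz functions come very close to being smooth. By a theorem of Johnson and Williams
\cite{JW}, they have a derivative at every point. The derivative can be discontinuous, however:
Kissin and Shulman \cite{KSh} showed that $x^2\sin(1/x)$ is operator Lipschitz.

For a function of $n$ variables one replaces $A$ and $B$ with $n$-tuples of commuting self-adjoint
operators. Functions in $B^1_{\infty,1}(\R^n)$ are again operator Lipschitz (see \cite{APPS} for
$n=2$ and \cite{NP} for all $n$), and an operator Lipschitz function is differentiable along every
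line, cf. \cite{AP3}. Operator Lipschitz maps of $\R^n$ can be composed, and they preserve both
bounded and trace class differences of tuples. They are therefore the natural changes of variables
in perturbation theory. We say that an atlas on a manifold is {\it operator Lipschitz} if its
transition maps are locally operator Lipschitz. Two questions arise.

\medskip

(a) {\it Which topological manifolds have an operator Lipschitz atlas?}

(b) {\it Can two homeomorphic manifolds with such atlases, for instance two smooth manifolds,
fail to be equivalent in the operator Lipschitz sense?}

\medskip

The two neighbouring classes suggest opposite answers. Transition maps of class $B^1_{\infty,1}$
are continuously differentiable, so by Whitney's theorem \cite{W} they give only smooth manifolds.
For them existence fails by Kervaire's example \cite{Ke}, and uniqueness by Milnor's \cite{Mi}.
For Lipschitz transition maps Sullivan \cite{Su} proved both existence and uniqueness in all
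dimensions other than $4$; a detailed account is given in \cite{TV}. Lipschitz changes of variables
suffice for the Schatten classes $\bS_r$ with $1<r<\infty$, see \cite{PS} and \cite{KPSS}, but not
for the trace norm or the operator norm. The maps in Sullivan's construction repeat a fixed pattern
at every scale near a sphere, so one cannot expect them to be differentiable along lines.

Our main result, proved in \S\:\ref{Main}, answers both questions.
{\it Every topological manifold of dimension $n\ge5$ has an operator Lipschitz atlas, and every
homeomorphism between two such manifolds can be approximated by homeomorphisms that are locally
operator Lipschitz together with their inverses.} Thus in several variables the step from
$B^1_{\infty,1}$ to operator Lipschitz functions, which was made for the trace formula in
\cite{Pe2} and \cite{AP1}, is the step from smooth manifolds to topological ones.

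The transition maps that we construct are differentiable at every point. So even a manifold with no
$C^1$ atlas has an atlas that is Lipschitz and everywhere differentiable. We know of no earlier
proof of this fact, whose statement involves no operators.

The general plan is Sullivan's: approximate by smooth maps in single charts, and glue the
approximations by extending embeddings that are close to the identity. His extension theorem uses
almost parallelizable hyperbolic manifolds. Ours uses Kirby's torus trick \cite{Ki} and two further
ingredients. The first is a winding of an infinite slab along a spiral, which gives a periodic map
compact support and creates only singularities of the type $x^2\sin(1/x)$. It works for handles of
positive index. The second removes the need for handles of index zero: near a generic point an
operator Lipschitz map is close to an affine one in the operator Lipschitz seminorm. In particular,
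we obtain the existence part of Sullivan's theorem without hyperbolic geometry. We do not recover his
uniqueness theorem for arbitrary Lipschitz atlases. Nor do we obtain a function-theoretic
description of the operator Lipschitz functions of several variables.

In \S\:\ref{Com} we collect the facts about commutators that will be needed. The two analytic
results are proved in \S\:\ref{Sing} and the extension theorem in \S\:\ref{Ext}. In
\S\:\ref{Pert} we return to perturbations of commuting tuples and discuss the dimensions $n\le4$.

\section{\bf Commutator estimates and Schur multipliers}
\label{Com}

We write $|x|$ for the Euclidean norm, $|x|_\infty$ for the maximum norm, and $B(x,r)$ for a closed
Euclidean ball. Smooth means $C^\infty$. Manifolds are Hausdorff, second countable and without
boundary.

It is convenient to work with commutators of matrices. For a function $f$ on a set $E\subset\R^n$,
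let $\|f\|_{\OL(E)}$ be the least $L\in[0,\infty]$ such that
$$
\|[f(A),X]\|\le L\,\|X\|_A,\qquad\|X\|_A\df\max_j\|[A_j,X]\|,
$$
for all commuting tuples $A=(A_1,\dots,A_n)$ of Hermitian matrices with joint spectrum in $E$ and
all matrices $X$ of the same size. The functions with finite seminorm form the space $\OL(E)$. For a
map into $\R^p$ we take the maximum of the seminorms of its coordinates. The following inequalities
come directly from the definition:
\begin{gather}
|f(x)-f(y)|\le\|f\|_{\OL(E)}|x-y|_\infty,\qquad x,y\in E,\label{lip}\\
\|fg\|_{\OL(E)}\le\|f\|_{\OL(E)}\sup_E|g|+\|g\|_{\OL(E)}\sup_E|f|,\label{prod}\\
\|f\circ h\|_{\OL(E)}\le\|f\|_{\OL(h(E))}\|h\|_{\OL(E)}.\label{chain}
\end{gather}
The seminorm is invariant under complex conjugation and scales like a Lipschitz constant. Next,
\begin{equation}
\label{exp}
\|[e^{\ri\xi\cdot A},X]\|\le(|\xi_1|+\dots+|\xi_n|)\|X\|_A,\qquad\xi\in\R^n.
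\end{equation}
If $f$ is smooth, we can multiply $f-f(x)$ by a cut-off function and apply \rf{exp} to the Fourier
integral of the product. This gives
\begin{equation}
\label{smooth}
\|f\|_{\OL(B(x,1))}\le\const\max_{1\le|\alpha|\le n+2}\ \sup_{B(x,3/2)}|\partial^\alpha f|.
\end{equation}

The next theorem is known, see \cite{A} and \cite{AP2}. We include a proof because we need Borel
factors.

\begin{thm}
\label{fact}
Let $E\subset\R^n$ be compact and let $L=\|f\|_{\OL(E)}<\infty$. There are Borel maps
$u_j,v_j:E\to\ell^2$, bounded in norm by $L^{1/2}$, such that
\begin{equation}
\label{razl}
f(x)-f(y)=\sum_{j=1}^n(x_j-y_j)\big(u_j(x),v_j(y)\big),\qquad x,y\in E.
\end{equation}
\end{thm}

\Pf First let $E$ be finite, and let $A_j$ be multiplication by $x_j$ on $\ell^2(E)$. The map
$([A_1,X],\dots,[A_n,X])\mapsto[f(A),X]$ is well defined on a subspace of the direct sum of $n$
matrix algebras. Its completely bounded norm is at most $L$, because the tuples $A\otimes I$ also
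have spectrum in $E$. Extend it to the whole direct sum with the same norm by Wittstock's theorem,
and average the extension over the left and right actions of the diagonal unitary matrices. The
average is still an extension, and on the $j$th summand it is a Schur multiplier $\Phi_j$ of norm
at most $L$. Such a multiplier has the form $\Phi_j(x,y)=(u_j(x),v_j(y))$ with vectors of norm at
most $L^{1/2}$. (For both facts see \cite{Pa}, Ch. 8.) Taking matrix units for $X$, we get
\rf{razl}.

In the general case, a limit of the Gram matrices of these vectors yields \rf{razl} on a countable
dense subset of $E$. Let $G$ be the closure of the graph of $(u_1,\dots,u_n,v_1,\dots,v_n)$ in the
product of $E$ and $2n$ balls of $\ell^2$ with the weak topology. Identity \rf{razl} holds for any
two points of $G$, since we can pass to the limit in one point and then in the other. The projection
$G\to E$ is a continuous surjection of compact metrizable spaces, and so it has a Borel section.
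$\bl$

\medskip

Let $A$ and $B$ be commuting self-adjoint tuples on Hilbert space with spectra in $E$ and spectral
measures $E_A$ and $E_B$. By \rf{razl} and the calculus of double operator integrals (see
\cite{AP2}, Ch. II),
$$
f(A)-f(B)=\sum_{j=1}^n\iint\big(u_j(x),v_j(y)\big)\,dE_A(x)(A_j-B_j)\,dE_B(y).
$$
Hence
\begin{equation}
\label{Sr}
\|f(A)-f(B)\|_{\bS_r}\le\|f\|_{\OL(E)}\sum_{j=1}^n\|A_j-B_j\|_{\bS_r},\qquad1\le r\le\infty,
\end{equation}
where $r=\infty$ stands for the operator norm. Conversely, a Lipschitz estimate in the operator
norm, applied to $B=e^{\ri tX}Ae^{-\ri tX}$ with $X=X^*$ and $t\to0$, shows that $f\in\OL(E)$. So
our definition gives the usual class.

\begin{lem}
\label{loc}
Let $f$ be a bounded function on $E\subset\R^n$ and let $r>0$. If $\|f\|_{\OL(Q)}\le L$ for all
$Q\subset E$ of diameter at most $r$, then
$$
\|f\|_{\OL(E)}\le L+c\,r^{-1}\sup_E|f|,
$$
where $c$ depends only on $n$.
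\end{lem}

\Pf We may assume that $r=1$. Take a real smooth function $\psi$ whose support has diameter at most
$1$ and such that $\int\psi^2=1$. Put
$$
X'\df\int_{\R^n}\psi(A-a)X\psi(A-a)\,da
=\int_{\R^n}e^{\ri\xi\cdot A}Xe^{-\ri\xi\cdot A}\,w(\xi)\,d\xi,
$$
where $w=(2\pi)^{-n}|\widehat\psi|^2$ is a rapidly decreasing probability density. The two integrals
are equal by Plancherel's formula, applied to each matrix entry in a joint eigenbasis of $A$. By
\rf{exp}, $\|X-X'\|\le\frac c2\|X\|_A$, and so
$\|[f(A),X-X']\|\le c\sup|f|\cdot\|X\|_A$.

Let $P_a$ be the spectral projection of $A$ for the support of $\psi(\cdot-a)$. The hypothesis,
applied on the range of $P_a$, gives $\|P_a[f(A),X]P_a\|\le L\|X\|_A$. We have
$$
[f(A),X']=\int\psi(A-a)\,P_a[f(A),X]P_a\,\psi(A-a)\,da\quad\mbox{and}\quad\int\psi(A-a)^2\,da=I.
$$
The Cauchy--Schwarz inequality now shows that $\|[f(A),X']\|\le L\|X\|_A$. $\bl$

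\medskip

In particular, a locally operator Lipschitz function on a compact set $E$ belongs to $\OL(E)$.

An {\it $\OL$ embedding} of an open set $U\subset\R^n$ is a homeomorphism $h$ of $U$ onto an open
subset of $\R^n$ such that $h$ and $h^{-1}$ are locally operator Lipschitz. By \rf{chain} and
\rf{smooth}, this class contains the smooth embeddings and is closed under composition. An
{\it $\OL$ manifold} is a manifold with an atlas whose transition maps are $\OL$ embeddings. An
{\it $\OL$ homeomorphism} between $\OL$ manifolds is a homeomorphism that is an $\OL$ embedding in
charts.

We call an $\OL$ embedding {\it differentiable} if it has a differential at every point. No
continuity of the differential is assumed. By \rf{lip} the differential is invertible, so the inverse
map is differentiable as well. An $\OL$ atlas is differentiable if its transition maps are.

\section{\bf Flat singularities and points of linearity}
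\label{Sing}

Our first theorem extends the example $x^2\sin(1/x)$ of \cite{KSh}, which corresponds to
$\theta(x)=|x|$ near the origin. The singular set may now be any closed set.

\begin{thm}
\label{flat}
Let $\theta:\R^n\to[0,1]$ satisfy $|\theta(x)-\theta(y)|\le|x-y|$. Let $F$ be a function on $\R^n$
such that $|F|\le L\theta^2$ and
$$
\|F\|_{\OL(B(x,\theta(x)^2))}\le L\quad\mbox{whenever}\quad F(x)\ne0.
$$
Then $F\in\OL(\R^n)$. Moreover, $F$ is differentiable at the zeros of $\theta$.
\end{thm}

\Pf If $\theta(x)=0$, then $|F(y)|\le L|y-x|^2$, which proves the last assertion.

Fix a finite set $E\subset\R^n$ and put $E_j=\{x\in E:\ \theta(x)\le2^{-j}\}$. Then $E_0=E$, and $F$
vanishes on $E_j$ for large $j$. Let $Q\subset E_j$ have diameter at most $2^{-j-2}$. Either
$Q\subset E_{j+1}$, or $\theta>2^{-j-2}$ everywhere on $Q$.

In the second case consider a subset of $Q$ of diameter at most $4^{-j-2}$. Either $F$ vanishes on
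it, or it lies in a ball $B(x,\theta(x)^2)$ with $F(x)\ne0$. Since $|F|\le4^{-j}L$ on $E_j$,
Lemma \ref{loc} gives $\|F\|_{\OL(Q)}\le(1+16c)L$.

A second application of Lemma \ref{loc}, with $r=2^{-j-2}$, gives
$$
\|F\|_{\OL(E_j)}\le\max\big\{(1+16c)L,\ \|F\|_{\OL(E_{j+1})}\big\}+4cL\,2^{-j}.
$$
By descending induction, $\|F\|_{\OL(E)}\le(1+24c)L$. This bound does not depend on $E$. $\bl$

\medskip

The second theorem says that an $\OL$ embedding can be made smooth near a given point. Its proof
rests on the Hilbert space factorization \rf{razl}, and does not apply to general Lipschitz maps.

\begin{thm}
\label{lin}
Let $f$ be an $\OL$ embedding of an open ball $O$ with centre $a$. There is an $\OL$ homeomorphism
$v$ of $\R^n$, equal to the identity outside a compact subset of $O$, such that $f\circ v$ is a
smooth embedding near $a$. If $f$ is differentiable, then $v$ can be chosen differentiable.
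\end{thm}

\Pf Apply Theorem \ref{fact} to each coordinate of $f$ on a closed ball in $O$. We get finitely many
Borel maps into $\ell^2$. By Baire's theorem, their restrictions to some dense $G_\delta$ subset
$\Omega$ of this ball are continuous in norm. Fix an interior point $x_0$ of the ball that belongs to
$\Omega$. We have
$$
(u_j(x),v_j(y))-(u_j(x_0),v_j(x_0))
=(u_j(x)-u_j(x_0),v_j(y))+(u_j(x_0),v_j(y)-v_j(x_0)).
$$
The norm of this kernel as a Schur multiplier on $\Omega\cap B(x_0,r)$ tends to $0$ as $r\to0$. By
\rf{razl}, there is an affine map $\ell$ with $\ell(x_0)=f(x_0)$ such that
$\|f-\ell\|_{\OL(\Omega\cap B(x_0,r))}\to0$. Passing to real parts, we may assume that $\ell$ is
real. As $f$ is continuous and $\Omega$ is dense, we may omit $\Omega$ here. The map $\ell$ is
invertible, because $f^{-1}$ is locally Lipschitz.

Put $p=\ell^{-1}\circ f-\id$. Then $\e_r\df\|p\|_{\OL(B(x_0,r))}\to0$, and $|p|_\infty\le\e_rr$ on
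$B(x_0,r)$. Let $\chi$ be a smooth function supported in $B(0,1/2)$ and equal to $1$ near $0$. Put
$p_r(x)=\chi((x-x_0)/r)\,p(x)$, extended by zero to $\R^n$. A set of diameter at most $r/2$ either
lies in $B(x_0,r)$ or misses the support of $p_r$. So \rf{prod} and Lemma \ref{loc} give
$\|p_r\|_{\OL(\R^n)}\le\const\e_r$. Fix $r$ for which this is at most $1/2$.

By \rf{lip} and the contraction principle, $q\df\id+p_r$ is a homeomorphism of $\R^n$. Clearly,
$\|X\|_A\le\|X\|_{q(A)}+\frac12\|X\|_A$ for all $A$ and $X$, whence
$\|q^{-1}\|_{\OL(\R^n)}\le2$. Near $x_0$ we have $f\circ q^{-1}=\ell$. It remains to put
$v=q^{-1}\circ v_0$, where $v_0$ is a diffeomorphism with compact support in $O$ that takes $a$ to
$x_0$. If $f$ is differentiable, then so are $q$ and $v$. $\bl$

\section{\bf Extension of embeddings close to the identity}
\label{Ext}

For a map $h$ from a subset of $\R^n$ to $\R^n$ we put $D(h)\df\sup|h(x)-x|$. By a {\it cubical
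complex} we mean a finite union of closed cubes of a lattice $r\Z^n$, together with all their faces.
The purpose of this section is the following theorem, which holds in every dimension.

\begin{thm}
\label{ext}
Let $K\subset\R^n$ be a cubical complex, let $U$ be an open neighbourhood of $K$, and let
$V\subset U$ be a neighbourhood of the set of vertices of $K$. There are an open set $N$ with
$K\subset N\subset U$ and positive numbers $C$, $\delta$ with the following property. If $h$ is an
$\OL$ embedding of $U$, $h=\id$ on $V$ and $D(h)<\delta$, then there is an $\OL$ homeomorphism $H$ of
$\R^n$ such that
$$
H=h\ \mbox{ on }\ N\qquad\mbox{and}\qquad D(H)\le CD(h).
$$
If $h$ is differentiable, then $H$ can be chosen differentiable.
\end{thm}

We shall use a consequence of Brouwer's fixed point theorem: if $h$ is continuous on $B(x,\delta)$
and $D(h)\le\delta$, then $x$ belongs to the image of $h$. In particular, an embedding $h$ of $\R^n$
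with $D(h)<\infty$ is onto.

Two lemmas are needed. In both of them $\R^n=\R^k\times\R^m$ with $k,m\ge1$, points are written as
$x=(z,y)$, and
$$
Y\df\R^k\times[-1,1]^m,\qquad R\df m+10.
$$
We say that a map is {\it confined} if it fixes all points of its domain with $|z|_\infty\ge1$. A map
of $\R^n$ is {\it periodic} if it commutes with the translations by $\{0\}\times(6\Z)^m$. The
constants $C$ and the required smallness of $D(\cdot)$ do not depend on the given map; in particular,
they do not depend on its operator Lipschitz seminorm.

The first lemma is the wrapping construction of Edwards, a form of the torus trick; see \cite{EK}
and \cite{Si}. We give the proof to show that it uses only compositions and inverses.

\begin{lem}
\label{wrap}
Let $h$ be a confined $\OL$ embedding of $\R^k\times(-R,R)^m$ with $D(h)$ sufficiently small. There
is a confined periodic $\OL$ homeomorphism $g$ of $\R^n$ such that $g=h$ on $Y$ and
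$D(g)\le CD(h)$. It is differentiable if $h$ is.
\end{lem}

\Pf Put $U_i=\R^{k+i}\times(-R+i,R-i)^{m-i}$. We construct confined $\OL$ embeddings $g_i$ of $U_i$,
$0\le i\le m$, such that $g_i=h$ on $Y$, $D(g_i)\le CD(h)$, and $g_i$ commutes with the translations
by $6$ in $y_1,\dots,y_i$. We start with $g_0=h$ and end with $g=g_m$.

Suppose that $q=g_{i-1}$ has been constructed, and write $t=y_i$. Let $T$ be the translation by $6$
in $t$. Fix a smooth function $\tau$ with $\tau'\ge1$ such that $\tau(t)=t-6$ for $t\le2$ and
$\tau(t)=t$ for $t\ge3$. Let $S$ be the diffeomorphism of $\R^n$ that replaces $t$ with $\tau(t)$.
Put
$$
\widetilde q\df q\circ(S^{-1}q^{-1}S)\circ(TqT^{-1}).
$$
If $D(q)$ is small, the remark before the lemma shows that $\widetilde q$ is defined on the part of
$U_i$ where $-5/2<t<5$. It is a confined $\OL$ embedding, it commutes with the earlier translations,
and $D(\widetilde q)\le3D(q)$.

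For $t<3/2$ the second and third factors cancel, so $\widetilde q=q$. For $t>7/2$ the first and
second factors cancel, so $\widetilde q=TqT^{-1}$. Hence $\widetilde q\,T=T\widetilde q$ for
$-5/2<t<-1$, and $\widetilde q$ extends to a map $g_i$ on $U_i$ that commutes with $T$.

Two points with the same image under $g_i$ are less than $1$ apart. A power of $T$ takes both of
them to the region $-5/2<t<5$, where $g_i$ is injective. Thus $g_i$ is an $\OL$ embedding. It agrees
with $q$ for $|t|\le1$, and so it has all the required properties. $\bl$

\medskip

The second lemma is the main step.

\begin{lem}
\label{spiral}
Let $b>1$. Let $g$ be a confined periodic $\OL$ homeomorphism of $\R^n$ with $D(g)$ sufficiently
small. There is an $\OL$ homeomorphism $G$ of $\R^n$ such that $G=g$ on $Y$, $G=\id$ outside
$[-b,b]^n$, and $D(G)\le CD(g)$. It is differentiable if $g$ is.
\end{lem}

\Pf We embed a neighbourhood of the slab $Z\df\{|z|_\infty\le1\}$ in a bounded region and transplant
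$g$ there.

\medskip

{\it Step 1. The spiral.} Put $a=\sqrt m+1$ and $\zeta=a+3$. Choose a smooth injective curve
$\gamma:[0,\infty)\to\C$ with $\gamma'\ne0$ and $|\gamma-\zeta|>1$ such that
$$
\gamma(t)=t\ \ (t\le a),\qquad\re\gamma(t)>a\ \ (t>a),\qquad
\gamma(t)=\zeta+\Big(1+\frac1t\Big)e^{\ri t}\ \ (t\ge t_1),
$$
where $t_1$ is large. To get one, follow the real axis up to the outer turn of the spiral and round
off the corner. Choose a smooth unit vector field $\nu(t)$ transversal to $\gamma'(t)$, with
$\nu(t)=\ri$ for $t\le a$ and $\nu(t)=-e^{\ri t}$ for $t\ge t_1$. This is possible because both
prescribed vectors point to the left of the curve. Put
$$
\Gamma(t,s)\df\gamma(t)+s\nu(t),\qquad t\ge0,\quad|s|<\eta(1+t)^{-2}.
$$

For small $\eta\in(0,1)$ the map $\Gamma$ is an immersion and $|\Gamma-\zeta|>1$. It is also
injective. Indeed, an equality $\Gamma(t,s)=\Gamma(t',s')$ with $t_1\le t<t'$ would give
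$t'\ge t+2\pi$ and $1/t-1/t'=s-s'$, which contradicts the bounds on $s$ and $s'$. For $t\le t_1+1$
injectivity follows from the tubular neighbourhood theorem. Finally, $\gamma([0,t_1])$ is at a
positive distance from $\gamma([t_1+1,\infty))$. Note also that $\re\Gamma(t,s)>\sqrt m$ for
$t\ge a$.

\medskip

{\it Step 2. The embedding.} Choose an increasing diffeomorphism $\rho\mapsto t(\rho)$ of
$[0,\infty)$ and a smooth positive function $\kappa$ such that
$$
t(\rho)=\rho,\quad\kappa(\rho)=\kappa_0\quad(\rho\le a);\qquad
t(\rho)=\log\rho,\quad\kappa(\rho)=\kappa_0/\rho\quad(\rho\mbox{ large}).
$$
Multiplying $\kappa$ by a small constant, we may assume that $3\kappa(\rho)<\eta(1+t(\rho))^{-2}$ for
all $\rho$. Write $z=(z_1,z')$. On $Z^+\df\{|z|_\infty<3\}$ define
$$
e(z_1,z',y)\df\Big(\im\Gamma(t,\kappa z_1),\ \kappa z',\ \re\Gamma(t,\kappa z_1)\frac y{|y|}\Big),
\qquad t=t(|y|),\quad\kappa=\kappa(|y|).
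$$
For $|y|\le a$ this is the linear map $J(z,y)\df(\kappa_0z,y)$. By Step 1, $e$ is a diffeomorphism of
$Z^+$ onto a bounded open set, and the points with $|y|\ge a$ are mapped outside $Y$.

Put $\sigma(x)=(1+|y|)^{-1}$. We claim that there is $C_0$ such that for every $x\in Z$, with
$\sigma=\sigma(x)$,
\begin{equation}
\label{geom}
\begin{gathered}
\|e\|_{\OL(B(x,1))}\le C_0\sigma,\qquad B\big(e(x),\sigma/C_0\big)\subset e\big(B(x,1/2)\big),\\
\|e^{-1}\|_{\OL(B(e(x),\sigma/C_0))}\le C_0/\sigma.
\end{gathered}
\end{equation}
By \rf{smooth} and the inverse function theorem, it suffices to check that on $B(x,3/2)$ the
derivatives of $\sigma^{-1}e$ of each positive order, and the inverse of its differential, are bounded
uniformly in $x\in Z$. For bounded $|y|$ this follows from compactness. For large $|y|$ the map $e$ is
the composition of
$$
(z,y)\mapsto(t,\omega,s)=\big(\log|y|,\ y/|y|,\ \kappa_0z/|y|\big)\in\R\times S^{m-1}\times\R^k
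$$
and
$$
(t,\omega,s)\mapsto\big(\im\Gamma(t,s_1),\ s',\ \re\Gamma(t,s_1)\,\omega\big).
$$
The derivatives of positive order of the first map are $O(1/|y|)$, and the inverse of its
differential is $O(|y|)$. For the second map we have
$\Gamma(t,s_1)=\zeta+(1+1/t-s_1)e^{\ri t}$ with $t$ large and $s_1$ small, and $\re\Gamma\ge1$. So its
derivatives and the inverse of its differential are bounded. This proves \rf{geom}.

\medskip

{\it Step 3. The singularity is flat.} Consider the Lipschitz function
$$
d(z,y)\df\big||y|+\ri z_1-\zeta\big|-1
$$
on $\R^n$. The function $d\circ e$ is positive on $Z$, and for large $|y|$,
$$
d(e(z,y))=\frac1{\log|y|}-\frac{\kappa_0z_1}{|y|},\qquad\mbox{so that}\qquad
\frac1{d(e(z,y))}=\log|y|+o(1).
$$
Put $\theta=c_0\exp(-1/(2d))$ where $d>0$, and $\theta=0$ elsewhere. If $c_0>0$ is small enough, then
$\theta$ is as in Theorem \ref{flat}, and for some $c_1>0$,
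\begin{equation}
\label{theta}
c_1\sigma(x)\le\theta(e(x))^2\le\sigma(x)/C_0,\qquad x\in Z.
\end{equation}

Since $g$ is confined, it maps $Z^+$ onto itself. Define a bijection $G_0$ of $\R^n$ by
$G_0=e\circ g\circ e^{-1}$ on $e(Z^+)$ and $G_0=\id$ elsewhere. The map $F\df G_0-\id$ vanishes off
$e(Z)$. Assume that $D(g)\le1/2$. By \rf{geom} and \rf{lip},
\begin{equation}
\label{disp}
|F(e(x))|=|e(g(x))-e(x)|\le\sqrt n\,C_0\,\sigma(x)D(g),\qquad x\in Z.
\end{equation}
As $g$ is periodic and $Z$ is compact modulo the periods, the seminorms $\|g\|_{\OL(B(x,1/2))}$,
$x\in Z$, have a finite upper bound $L_g$. Moreover, $g$ maps $B(x,1/2)$ into $B(x,1)$. So
\rf{chain} and \rf{geom} give
$$
\|F\|_{\OL(B(e(x),\sigma(x)/C_0))}\le C_0^2L_g+1,\qquad x\in Z.
$$
Together with \rf{theta} and \rf{disp}, this shows that Theorem \ref{flat} applies to the coordinates
of $F$. Hence $G_0$ is operator Lipschitz on $\R^n$. The same argument applies to $g^{-1}$, so $G_0$
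is an $\OL$ homeomorphism. By \rf{disp}, $D(G_0)\le CD(g)$.

Suppose that $g$ is differentiable. Then $G_0$ is differentiable on $e(Z^+)$ and off the closure of
$e(Z)$. Every remaining point is a limit of points $e(x)$, $x\in Z$, with $\sigma(x)\to0$. It is
therefore a zero of $\theta$, and $G_0$ is differentiable there by Theorem \ref{flat}.

\medskip

{\it Step 4. Normalization.} By the properties of $e$ noted in Step 2, the homeomorphism
$G_1=J^{-1}G_0J$ coincides with $g$ on $Y$. It is the identity outside a bounded set. Let $\f$ apply
to every coordinate an increasing Lipschitz diffeomorphism of $\R$ onto $(-b,b)$ that is the identity
near $[-1,1]$. Put $G=\f G_1\f^{-1}$ on $(-b,b)^n$ and $G=\id$ elsewhere. Then $D(G)\le CD(g)$. If
$D(g)$ is small, then $G=g$ on $[-1,1]^n$. Both $G$ and $g$ fix the other points of $Y$. $\bl$

\medskip

{\bf Proof of Theorem \ref{ext}.} List the faces $\Delta_1,\Delta_2,\dots$ of $K$ of positive
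dimension in the order of nondecreasing dimension. Let $K_j$ be the union of all the vertices and of
$\Delta_1,\dots,\Delta_j$. We construct open sets $N_j$ with $K_j\subset N_j\subset U$, independent of
$h$, and $\OL$ homeomorphisms $H_j$ of $\R^n$ such that $H_j=h$ on $N_j$ and $D(H_j)\le C_jD(h)$. Let
$N_0$ be the interior of $V$ and let $H_0=\id$.

Suppose that $N_{j-1}$ and $H_{j-1}$ have been found. Put $k=\dim\Delta_j$ and $m=n-k$. The boundary
of $\Delta_j$ lies in $K_{j-1}$, and its relative interior does not meet $K_{j-1}$. Choosing first
the scale of $z$ and then the scale of $y$, we find affine coordinates and numbers $1<b<b_1$, all
independent of $h$, such that:

\smallskip

(i) $\Delta_j=[-b_1,b_1]^k\times\{0\}$, and the box $\Pi\df[-b_1,b_1]^k\times(-R,R)^m$ lies in $U$;

(ii) the part of $\Pi$ where $|z|_\infty\ge1$ lies in $N_{j-1}$;

(iii) the cube $[-b,b]^n$ does not meet $K_{j-1}$.

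\smallskip

The embedding $h'=H_{j-1}^{-1}\circ h$ is the identity on $N_{j-1}$. Restrict it to $\Pi$ and extend
it by the identity to $\R^k\times(-R,R)^m$. If $D(h')<b_1-1$, then by (ii) we obtain a confined $\OL$
embedding. Lemmas \ref{wrap} and \ref{spiral} provide an $\OL$ homeomorphism $G$ of $\R^n$ such that
$G=h'$ on $\Pi\cap Y$, $G=\id$ outside $[-b,b]^n$, and $D(G)\le CD(h')$. If $m=0$, the extension of
$h'$ by the identity is itself such a $G$. Put
$$
H_j=H_{j-1}\circ G,\qquad
N_j=\big(N_{j-1}\setminus[-b,b]^n\big)\cup\big((-b_1,b_1)^k\times(-1,1)^m\big).
$$
By (iii), $N_j$ contains $K_j$. On $N_j$ we have $G=h'$, and so $H_j=h$. After finitely many steps we
obtain $N$ and $H$. Each step preserves differentiability. $\bl$

\section{\bf Existence and uniqueness of operator Lipschitz structures}
\label{Main}

We can now prove the main result. We state it as two theorems.

\begin{thm}
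\label{uniq}
Let $f:M\to M'$ be a homeomorphism of $\OL$ manifolds of dimension $n\ge5$. Let $d$ be a metric
defining the topology of $M$, and let $\e$ be a positive continuous function on $M$. There is a
homeomorphism $v$ of $M$ such that $d(v(x),x)<\e(x)$ for all $x$ and $f\circ v$ is an $\OL$
homeomorphism. If both atlases are differentiable, then $f\circ v$ can be made differentiable.
\end{thm}

\begin{thm}
\label{exist}
Every topological manifold of dimension $n\ge5$ has a differentiable $\OL$ atlas.
\end{thm}

We use two classical results on homeomorphisms. The first is due to Kirby and Siebenmann.

\medskip

{\bf Theorem A.} {\it Let $n\ge5$, let $V\subset\R^n$ be a finite, possibly empty, union of disjoint
closed balls, and let $f:\R^n\to\R^n$ be a topological embedding that is a smooth embedding near $V$.
For every $\delta>0$ there is a homeomorphism $u$ of $\R^n$ such that $u=\id$ on $V$, $D(u)<\delta$,
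and $f\circ u$ is a smooth embedding.}

\medskip

This is a special case of the results of \cite{KSi}. The smooth structure on $\R^n$ induced by $f$ is
the standard one near $V$. By the classification theorem (Essay IV, Th. 10.1), the concordance classes
of such structures rel $V$ correspond to the homotopy classes of maps $\R^n\to{\rm TOP}/{\rm O}$ rel
$V$. There is only one class, because $\R^n/V$ has the homotopy type of a wedge of circles (for
$V\ne\varnothing$) and ${\rm TOP}/{\rm O}$ is connected and simply connected (Essay V, \S\:5).
Concordant structures are related by an arbitrarily small isotopy rel $V$ (Essay I, Th. 4.1).

The second result follows from the deformation theorem of Edwards and Kirby (\cite{EK}, Th. 5.1).

\medskip

{\bf Theorem B.} {\it Let $P,Q\subset\R^n$ be compact sets with open neighbourhoods $O$ and $N$
respectively, and let $\e>0$. There is $\delta>0$ with the following property. If $w$ is a
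homeomorphism of $\R^n$, $w=\id$ on $N$ and $D(w)<\delta$, then there is a homeomorphism $w'$ of
$\R^n$ such that $D(w')<\e$, $w'=w$ near $P$, and $w'=\id$ near $Q$ and outside a compact subset
of $O$.}

\medskip

We first solve the problem in one chart.

\begin{lem}
\label{chart}
Let $n\ge5$ and let $f:\R^n\to\R^n$ be a topological embedding that is an $\OL$ embedding near a
closed set $S$. Let $P$ be a compact subset of a bounded open set $O$, and let $\e>0$. There is a
homeomorphism $v$ of $\R^n$ such that $v=\id$ outside $O$, $D(v)<\e$, and $f\circ v$ is an $\OL$
embedding near $S\cup P$. If $f$ is differentiable near $S$, then $f\circ v$ can be made
differentiable near $S\cup P$.
\end{lem}

\Pf Let $f$ be an $\OL$ embedding on the open set $W\supset S$. Choose an open set $O_1\supset P$
with $\overline{O_1}\subset O$. Put $Q=S\cap\overline{O_1}$, and choose a cubical complex $K$ with
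$Q\subset K\subset W\cap O$.

Apply Theorem \ref{lin} in small disjoint balls in $W\cap O$ centred at the vertices of $K$. This
replaces $f$ with $f\circ v_0$, where $v_0$ is an $\OL$ homeomorphism supported in these balls and
$D(v_0)<\e/2$. The new map is still an $\OL$ embedding on $W$. So we may assume that $f$ is a smooth
embedding near a union $V\subset W$ of disjoint closed balls centred at the vertices, and look for
$v$ with $D(v)<\e/2$.

Let $N$ and $C$ be given by Theorem \ref{ext} for $K$, $W$ and $V$. They are fixed from now on. For a
small $\delta>0$, take $u$ from Theorem A and put $g=f\circ u$. The homeomorphism
$h\df u^{-1}=g^{-1}\circ f$ is an $\OL$ embedding on $W$, since $g$ is a smooth embedding. Also
$h=\id$ on $V$ and $D(h)<\delta$. By Theorem \ref{ext}, there is an $\OL$ homeomorphism $H$ of $\R^n$
such that $H=h$ on $N$ and $D(H)\le C\delta$. (If $K$ is empty, take $H=\id$.)

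Put $w=u\circ H$. Then $w=\id$ on $N$ and $D(w)\le(C+1)\delta$. Furthermore,
$$
f\circ w=g\circ H
$$
is an $\OL$ embedding of the whole of $\R^n$. If $\delta$ is small enough, Theorem B gives a
homeomorphism $v$ such that $D(v)<\e/2$, $v=w$ near $P$, and $v=\id$ near $Q$ and outside a compact
subset of $O_1$. Thus $f\circ v=g\circ H$ near $P$, and $f\circ v=f$ near $S$. The assertion about
differentiability follows from those in Theorems \ref{lin} and \ref{ext}. $\bl$

\medskip

{\bf Proof of Theorem \ref{uniq}.} We may assume that $M$ is connected. Composing charts with
diffeomorphisms of balls onto $\R^n$, we obtain arbitrarily small $\OL$ charts with image $\R^n$.
Choose a locally finite sequence of relatively compact domains $U_i$ of such charts, and compact sets
$P_i\subset U_i$ that cover $M$, so that each $f(\overline{U_i})$ lies in the domain $U'_i$ of a chart
of $M'$. Fix also a compatible metric $d_1$ on $M$ whose closed balls are compact.

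We construct homeomorphisms $v_i$ of $M$, with compact support in $U_i$, such that the maps
$w_i=v_1\circ\dots\circ v_i$, $w_0=\id$, have the following properties:

\smallskip

(i) $f\circ w_i$ is an $\OL$ embedding, in charts, near $P_1\cup\dots\cup P_i$;

(ii) $f(w_i(\overline{U_j}))\subset U'_j$ for all $j$;

(iii) $d(w_i(x),w_{i-1}(x))<2^{-i-1}\e(x)$ and $d_1(w_i(x),w_{i-1}(x))<2^{-i}$ for all $x$.

\smallskip

To find $v_i$, apply Lemma \ref{chart} to $f\circ w_{i-1}$ in the charts $U_i$ and $U'_i$, with
$P=P_i$ and $S=U_i\cap(P_1\cup\dots\cup P_{i-1})$. This gives (i). The homeomorphism $v_i$ has support
in a fixed compact set and can be taken arbitrarily close to the identity. Since only finitely many
$U_j$ meet $U_i$, we can also ensure (ii) and (iii).

By local finiteness, the sequence $w_i$ stabilizes near every point. Its limit $v$ is therefore an
open embedding of $M$ in $M$, and $f\circ v$ is an $\OL$ embedding in charts. By (iii),
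$d(v(x),x)<\e(x)$ and $d_1(v(x),x)\le1$. The second inequality shows that $v$ is proper. So its image
is both open and closed, and $v$ is a homeomorphism. For differentiable atlases we use the last
assertion of Lemma \ref{chart} at each step. $\bl$

\medskip

{\bf Proof of Theorem \ref{exist}.} Fix a metric $d$ on the manifold $M$, and cover $M$ with a
sequence of topological charts $\f_i:\R^n\to U_i$. We make the charts compatible one at a time.
Suppose that $\f_1,\dots,\f_{i-1}$ already form a differentiable $\OL$ atlas on
$U_1\cup\dots\cup U_{i-1}$.

The open set $W=U_i\cap(U_1\cup\dots\cup U_{i-1})$ has two differentiable $\OL$ atlases, one given by
$\f_i$ and the other by the earlier charts. Apply Theorem \ref{uniq} to the identity map of $W$. We
get a differentiable $\OL$ homeomorphism $v$ from the first structure to the second such that
$$
d(v(x),x)<\tfrac12\min\{1,\dist(x,M\setminus W)\},\qquad x\in W.
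$$
This inequality shows that $v$ extends by the identity to a homeomorphism of $U_i$. Replace $\f_i$
with $v\circ\f_i$. The new chart has the same image and is compatible with the earlier ones, which
have not been changed. $\bl$

\section{\bf Perturbations of commuting tuples with spectrum on a manifold}
\label{Pert}

We call a compact set $M\subset\R^p$ an {\it $\OL$ submanifold} of dimension $n$ if it is covered by
relatively open sets that have homeomorphisms onto open subsets of $\R^n$, locally operator Lipschitz
in both directions. Compact smooth submanifolds are examples. In the language of operators the main
result reads as follows.

\begin{thm}
\label{tuples}
Let $n\ge5$.

{\em(i)} Every compact topological $n$-manifold is homeomorphic to an $\OL$ submanifold of some
$\R^p$.

{\em(ii)} Let $M\subset\R^p$ and $M'\subset\R^q$ be homeomorphic $\OL$ submanifolds of dimension $n$.
There are a homeomorphism $h=(h_1,\dots,h_q)$ of $M$ onto $M'$ and a number $C$ such that
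$$
C^{-1}\max_j\|A_j-B_j\|_{\bS_r}\le\max_i\|h_i(A)-h_i(B)\|_{\bS_r}\le C\max_j\|A_j-B_j\|_{\bS_r}
$$
for $1\le r\le\infty$ and all commuting self-adjoint tuples $A$ and $B$ with spectra in $M$. The map
$f\mapsto f\circ h$ is an isomorphism of the algebra $\OL(M')$ onto $\OL(M)$.
\end{thm}

\Pf (i) By Theorem \ref{exist}, there is a finite $\OL$ atlas $\psi_i:U_i\to\R^n$. Choose functions
$\chi_i\ge0$ with $\sum\chi_i>0$ such that $\chi_i$ is smooth and compactly supported in the $i$th
chart. The map $\iota=(\chi_i,\chi_i\psi_i)_i$ is injective and locally operator Lipschitz in every
chart. On the set where $\chi_i>0$, the chart $\psi_i$ is a smooth function of $\iota$. So the image
of $\iota$ is an $\OL$ submanifold.

(ii) By Theorem \ref{uniq} and \rf{chain}, there is a homeomorphism $h:M\to M'$ that is locally
operator Lipschitz together with its inverse. By Lemma \ref{loc}, both maps are operator Lipschitz.
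It remains to apply \rf{Sr} and \rf{chain} to $h$ and to $h^{-1}$. $\bl$

\medskip

Thus $h$ identifies the pairs of tuples with trace class differences, the algebras of operator
Lipschitz test functions, and the functionals $f\mapsto\trace(f(A)-f(B))$ on these algebras. This
applies, for example, to the round sphere $S^7$ and any of Milnor's exotic spheres. No such
identification is possible for test functions of class $B^1_{\infty,1}$, since it would make $h$ a
$C^1$ diffeomorphism.

It remains to consider low dimensions. For $n\le3$ every manifold has a smooth structure, and
homeomorphic smooth manifolds are diffeomorphic, see \cite{Mo} and \cite{Mu}. So Theorem \ref{exist}
holds, and so does Theorem \ref{tuples} for smooth submanifolds.

For $n=4$, Donaldson and Sullivan \cite{DS} found compact topological manifolds with no Lipschitz
atlas, and homeomorphic compact smooth manifolds that are not bi-Lipschitz equivalent. In view of
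\rf{lip}, Theorems \ref{uniq}, \ref{exist} and \ref{tuples} are all false in this dimension.

\begin{thebibliography}{KPSS}

\bibitem[A]{A} A.B. Aleksandrov, {\it Operator Lipschitz functions in several variables and M\"obius
transformations}, J. Math. Sci. {\bf209} (2015), 665--682.

\bibitem[AP1]{AP1} A.B. Aleksandrov and V.V. Peller, {\it Krein's trace formula for unitary operators
and operator Lipschitz functions}, Funct. Anal. Appl. {\bf50} (2016), 167--175.

\bibitem[AP2]{AP2} A.B. Aleksandrov and V.V. Peller, {\it Operator Lipschitz functions}, Russian
Math. Surveys {\bf71} (2016), 605--702.

\bibitem[AP3]{AP3} A.B. Aleksandrov and V.V. Peller, {\it Operator and commutator moduli of
continuity for normal operators}, Proc. London Math. Soc. {\bf105} (2012), 821--851.

\bibitem[APPS]{APPS} A.B. Aleksandrov, V.V. Peller, D. Potapov and F. Sukochev, {\it Functions of
normal operators under perturbations}, Adv. Math. {\bf226} (2011), 5216--5251.

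\bibitem[DS]{DS} S.K. Donaldson and D.P. Sullivan, {\it Quasiconformal $4$-manifolds}, Acta Math.
{\bf163} (1989), 181--252.

\bibitem[EK]{EK} R.D. Edwards and R.C. Kirby, {\it Deformations of spaces of imbeddings}, Ann. of
Math. {\bf93} (1971), 63--88.

\bibitem[F]{F} Yu.B. Farforovskaya, {\it An example of a Lipschitz function of selfadjoint operators
that yields a nonnuclear increment under a nuclear perturbation}, Zap. Nauchn. Sem. LOMI {\bf30}
(1972), 146--153 (Russian).

\bibitem[JW]{JW} B.E. Johnson and J.P. Williams, {\it The range of a normal derivation}, Pacific J.
Math. {\bf58} (1975), 105--122.

\bibitem[Ke]{Ke} M.A. Kervaire, {\it A manifold which does not admit any differentiable structure},
Comment. Math. Helv. {\bf34} (1960), 257--270.

\bibitem[Ki]{Ki} R.C. Kirby, {\it Stable homeomorphisms and the annulus conjecture}, Ann. of Math.
{\bf89} (1969), 575--582.

\bibitem[KSi]{KSi} R.C. Kirby and L.C. Siebenmann, {\it Foundational essays on topological manifolds,
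smoothings, and triangulations}, Ann. of Math. Studies {\bf88}, Princeton Univ. Press, 1977.

\bibitem[KPSS]{KPSS} E. Kissin, D. Potapov, V. Shulman and F. Sukochev, {\it Operator smoothness in
Schatten norms for functions of several variables: Lipschitz conditions, differentiability and
unbounded derivations}, Proc. London Math. Soc. {\bf105} (2012), 661--702.

\bibitem[KSh]{KSh} E. Kissin and V.S. Shulman, {\it On a problem of J.P. Williams}, Proc. Amer. Math.
Soc. {\bf130} (2002), 3605--3608.

\bibitem[Kr]{Kr} M.G. Krein, {\it On a trace formula in perturbation theory}, Mat. Sbornik {\bf33}
(1953), 597--626 (Russian).

\bibitem[Mi]{Mi} J. Milnor, {\it On manifolds homeomorphic to the $7$-sphere}, Ann. of Math. {\bf64}
(1956), 399--405.

\bibitem[Mo]{Mo} E.E. Moise, {\it Geometric topology in dimensions $2$ and $3$}, Springer, 1977.

\bibitem[Mu]{Mu} J. Munkres, {\it Obstructions to the smoothing of piecewise-differentiable
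homeomorphisms}, Ann. of Math. {\bf72} (1960), 521--554.

\bibitem[Pa]{Pa} V. Paulsen, {\it Completely bounded maps and operator algebras}, Cambridge Univ.
Press, 2002.

\bibitem[Pe1]{Pe1} V.V. Peller, {\it Hankel operators in the perturbation theory of unitary and
self-adjoint operators}, Funct. Anal. Appl. {\bf19} (1985), 111--123.

\bibitem[Pe2]{Pe2} V.V. Peller, {\it The Lifshitz--Krein trace formula and operator Lipschitz
functions}, Proc. Amer. Math. Soc. {\bf144} (2016), 5207--5215.

\bibitem[PS]{PS} D. Potapov and F. Sukochev, {\it Operator-Lipschitz functions in Schatten--von
Neumann classes}, Acta Math. {\bf207} (2011), 375--389.

\bibitem[Si]{Si} L.C. Siebenmann, {\it Deformation of homeomorphisms on stratified sets}, Comment.
Math. Helv. {\bf47} (1972), 123--163.

\bibitem[Su]{Su} D. Sullivan, {\it Hyperbolic geometry and homeomorphisms}, in: Geometric topology
(Athens, Ga., 1977), Academic Press, 1979, 543--555.

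\bibitem[TV]{TV} P. Tukia and J. V\"ais\"al\"a, {\it Lipschitz approximation and quasiconformal
extension}, Ann. Acad. Sci. Fenn. Ser. A I Math. {\bf6} (1981), 303--342.

\bibitem[W]{W} H. Whitney, {\it Differentiable manifolds}, Ann. of Math. {\bf37} (1936), 645--680.

\end{thebibliography}

\end{document}
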